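# Every log-concave distribution is certifiably anti-concentrated

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that sum-of-squares (SoS) of degree $\mathrm{poly}(1/\varepsilon)$, independent of the dimension, certifies the anti-concentration of every log-concave distribution, with the sharp constant up to an additive $\varepsilon$. Constant-degree certificates were previously known essentially only under rotational invariance. The main step is an SoS version of Prékopa's theorem that marginals of log-concave laws are log-concave. For every isotropic log-concave distribution we obtain list-decodable linear regression in time $d^{\mathrm{poly}(1/\alpha)}$, and a universal tester-learner for halfspaces with error $\mathrm{opt}+\varepsilon$ in time $d^{\mathrm{poly}(1/\varepsilon)}$.

## 1. Introduction

Kothari and Steurer [KS17] showed that an identifiability proof becomes an efficient algorithm once the distributional property it uses has a low-degree SoS certificate. Their property was a moment bound. Moment certificates are now known for Poincaré [KSt17], subgaussian [DHPT25] and log-concave [Sto26] distributions.

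When most of the data are outliers, regression needs a different property, *anti-concentration*: no thin slab contains much mass. Moment upper bounds do not imply it. The previous certificates are as follows.

- Karmalkar, Klivans and Kothari [KKK19] and Raghavendra and Yau [RY20] gave constant-degree certificates for Gaussians and light-tailed rotationally invariant laws. Extending them to broader families is called "an important open problem" in [KKK19].
- Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan [BKRTV24] gave certificates in quasi-polynomial time $n^{O_\varepsilon(\log d)}$. They require strictly subexponential tails and approximate independence of the coordinates. Their examples are anti-concentrated bounded product laws and $\ell_p$ balls with $p>1$.
- Gollakota, Klivans, Stavropoulos and Vasilyan [GKSV23] certify from fourth moments that a constant fraction of the mass lies outside a slab. This does not show that the mass inside is small.

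We settle the problem for all log-concave distributions. A law is *isotropic* if it has mean zero and identity covariance. Let $p[a,b]$ be the supremum of the mass of $[a,b]$ over isotropic log-concave laws on $\mathbb R$. Their densities are at most $1$ [LV07, Lemma 5.5], so $p[a,b]\le b-a$. Throughout, $d\ge2$, and $C,c$ and all implicit constants are universal.

**Theorem 1.** Let $0<\varepsilon<1/2$ and $m=\lceil\varepsilon^{-C}\rceil$. Draw $n\ge d^m$ independent points $x_i$ from an isotropic log-concave law on $\mathbb R^d$. With probability at least $1-\varepsilon$, for all $a\le b$, every degree-$m$ pseudo-expectation satisfying
$$|v|^2=1,\qquad w_i^2=w_i,\qquad w_i(\langle x_i,v\rangle-a)\ge0,\qquad w_i(b-\langle x_i,v\rangle)\ge0 \tag{1}$$
has $\tilde{\mathbb E}\,\frac1n\sum_iw_i\le p[a,b]+\varepsilon$. For an infinite endpoint, the corresponding constraint is omitted.

By SDP duality [JH16], the bound has a degree-$m$ SoS proof, up to arbitrarily small slack. The constant $p[a,b]$ is optimal by definition. The statement is affinely invariant: for covariance $\Sigma$, center the points and impose $v^T\Sigma v=1$. It also covers the constraint $w_i(\delta^2-\langle x_i,v\rangle^2)\ge0$ of [BKRTV24], because $2\delta(\delta\pm u)=(\delta\pm u)^2+\delta^2-u^2$.

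**Theorem 2 (list-decodable regression).** Suppose that $\alpha n\ge d^{\mathrm{poly}(1/\alpha)}$ of $n$ pairs $(x_i,y_i)$ are inliers and the others are arbitrary. The inlier covariates are independent draws from an unknown isotropic log-concave law. The inlier residuals $y_i-\langle x_i,\theta^*\rangle$ have mean square at most $\zeta^2$, and $|\theta^*|\le B_0$. Given $\alpha,\zeta,B_0$ and $0<\eta<B_0/2$, an algorithm with running time $(nd)^{\mathrm{poly}(1/\alpha)}\mathrm{polylog}(B_0/\eta)$ outputs $O(1/\alpha)$ vectors. With probability at least $0.99$, one of them is within $\eta+O(\zeta\alpha^{-3/2})$ of $\theta^*$.

Previous algorithms were limited by the certificates above. In particular, they needed quasi-polynomial time even for the solid cube.

**Theorem 3 (universal testable learning).** Let $\mathrm{opt}$ be the infimum of the errors of affine halfspaces under a law on $\mathbb R^d\times\{0,1\}$. There is a $d^{\mathrm{poly}(1/\varepsilon)}$-time algorithm that, given samples, either rejects or outputs a randomized classifier evaluable in the same time. It has two properties.

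1. For every law, the probability that it outputs a classifier of error above $\mathrm{opt}+\varepsilon$ is at most $0.01$.
2. For every law with isotropic log-concave marginal, it rejects with probability at most $0.01$.

The universal tester-learner of [GKSV23] runs in fully polynomial time but has error $O(\mathrm{opt})+\varepsilon$. Even without testing, the best exponents we know for error $\mathrm{opt}+\varepsilon$ under log-concave marginals are exponential in a power of $1/\varepsilon$ [KKMS08, KKM13]. Polynomial exponents in Theorems 2 and 3 are necessary for statistical-query algorithms, already for Gaussians [DKPPS21, DKPZ21]. We have not optimized the polynomials.

**Use of KLS.** Section 5 uses the recently proved Kannan–Lovász–Simonovits conjecture [BKL26, Theorem 1.1]: isotropic log-concave laws satisfy $\operatorname{Var}f\le C_P\,\mathbb E|\nabla f|^2$ with a universal $C_P$. Without it, our results hold with exponents that are also polynomial in the law's Poincaré constant.

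**Approach.** The marginal of a Gaussian is the same in every direction, which makes its certificate univariate. In general the marginal depends on $v$. We show that its log-concavity is nevertheless visible to SoS. Prékopa's theorem follows from a Poincaré inequality on the hyperplanes orthogonal to $v$, but conditioning on a hyperplane is not polynomial in $v$. Section 3 replaces conditioning by orthogonality to finitely many powers of $\langle x,v\rangle$. Section 4 deduces the SoS Prékopa theorem for strongly log-concave laws. Section 5 removes strong log-concavity, and Section 6 gives the algorithms.

## 2. Preliminaries

A degree-$m$ *pseudo-expectation* $\tilde{\mathbb E}$ is a linear functional on polynomials of degree at most $m$ that is nonnegative on squares and has $\tilde{\mathbb E}1=1$. It satisfies $g=0$ if it vanishes on multiples of $g$. It satisfies $g\ge0$ if it is nonnegative on $g$ times squares. Through Section 5, all pseudo-expectations satisfy $|v|^2=1$, and identities are understood modulo this relation.

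If $f(x,v)$ is a polynomial in $v$ with square-integrable coefficients, put
$$\|f\|^2=\tilde{\mathbb E}\,\mathbb E_x f^2,$$
summing over entries for vectors and matrices. Polynomials in $v$ of degree at most $m/2$, modulo those of norm zero, form a Hilbert space, and $f$ takes values in it. Hence Jensen's inequality for squares, Poincaré inequalities and $L^2$ operator bounds all apply to $f$: apply them to its coordinates in an orthonormal basis.

We use *quadrature* [Sch17, Chapter 9]. A linear functional on univariate polynomials of degree at most $2j+2$ that is nonnegative on squares agrees, through degree $2j+1$, with a finitely supported positive measure.

Call a probability measure $\nu$ on $\mathbb R$ *$(\Lambda,D)$-regular* if $\|s\|_{L^p(\nu)}\le\sqrt{\Lambda p}$ for all even $2\le p\le D$. Write $W_1$ for the Wasserstein distance.

Write $X\in\mathrm{SLC}(\Lambda)$ if $X$ is centered and has density $e^{-V}$ with $V-|x|^2/(2\Lambda)$ convex. Such an $X$ has Poincaré constant at most $\Lambda$, and the parameters add under independent sums. Hargé's inequality [Har04] states that $\mathbb Eg(X)\le\mathbb Eg(\sqrt\Lambda G)$ for convex $g$, where $G$ is standard Gaussian.

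**Lemma 4.** Let $X\in\mathrm{SLC}(\Lambda)$, and let $\mathbf n$ be a vector of affine polynomials in $v$ with $|\mathbf n|^2=1$. For every polynomial $P(v)$, whenever the degree permits,
$$\|P\langle X,\mathbf n\rangle^j\|^2\le(2\Lambda j)^j\|P\|^2.$$

*Proof.* We use a convexity observation of [DHPT25]. The function $x\mapsto\tilde{\mathbb E}[P^2\langle x,\mathbf n\rangle^{2j}]$ is convex, since its second directional derivatives are pseudo-expectations of squares. Apply Hargé's inequality. ∎

**Lemma 5.** Let $\Lambda,D\ge1$. For every $1$-Lipschitz $h:\mathbb R\to\mathbb R$ there is a polynomial $\hat h$ of degree at most $D$ such that
$$\|h-\hat h\|_{L^4(\nu)}\le C\sqrt{\Lambda/D}$$
for every $(\Lambda,4D)$-regular $\nu$. Its nonconstant coefficients have absolute sum at most $C^D\sqrt\Lambda$. In particular, two such measures with the same first $D$ moments are within $C\sqrt{\Lambda/D}$ in $W_1$.

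*Proof.* Assume $h(0)=0$ and put $T=16\sqrt{\Lambda D}$. Jackson's theorem gives $\hat h$ with error $CT/D$ on $[-T,T]$. It is bounded by $CT$ there. Chebyshev's extremal inequalities give the coefficient bound, and also $|h|+|\hat h|\le CT(2|s|/T)^D$ outside $[-T,T]$. This last function has $L^4(\nu)$ norm at most $CT4^{-D}$. ∎

## 3. A Poincaré inequality on pseudo-slices

Let $\pi=e^{-V}$ be a centered probability density, with $V$ smooth and $I\preceq\nabla^2V\preceq\beta I$. Let $\mathbf n$ be as in Lemma 4, and put
$$Y=\langle\mathbf n,x\rangle,\qquad Q=I-\mathbf n\mathbf n^T,\qquad \partial_{\mathbf n}=\langle\mathbf n,\nabla\rangle.$$
All derivatives are in $x$.

**Proposition 6.** Let $k\ge2$, and let $f(x,v)$ be a polynomial with $\mathbb E_\pi[fY^i]=0$ for $0\le i<k$. If $\tilde{\mathbb E}$ has degree at least $2\deg_vf+Ck^8\beta^2$, then
$$(k-1)\|f\|^2\le\|\partial_{\mathbf n}f\|^2+k\|Q\nabla f\|^2.$$

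The proof iterates Bochner's formula, in the spirit of [CFM04], for a metric that depends on $v$. Define
$$A=\mathbf n\mathbf n^T+kQ,\qquad \mathcal E(f)=\langle\nabla f,A\nabla f\rangle=\|\partial_{\mathbf n}f\|^2+k\|Q\nabla f\|^2.$$
Let $\nabla^*U=\nabla V\cdot U-\operatorname{div}U$, $L=\nabla^*\nabla$ and $L_A=\nabla^*A\nabla$. A *test function* is a polynomial in $v$ with coefficients in $C_c^\infty$.

Let $\varphi$ be a test function with Hessian $H$. Two integrations by parts give, for $B,B'\in\{I,A\}$,
$$\langle L_B\varphi,L_{B'}\varphi\rangle=\tilde{\mathbb E}\,\mathbb E_\pi\left[\operatorname{tr}(BHB'H)+(B\nabla\varphi)^T\nabla^2V\,(B'\nabla\varphi)\right]. \tag{2}$$
Moreover,
$$\operatorname{tr}(AHAH)=(\mathbf n^TH\mathbf n)^2+2k|QH\mathbf n|^2+k^2|QHQ|_F^2, \tag{3}$$
and the same expression with $k=1$ equals $|H|_F^2$. For $u=\partial_{\mathbf n}\varphi$ we have $\nabla u=H\mathbf n$. Therefore
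$$\|L_A\varphi\|^2\ge\mathcal E(u)+\|u\|^2+k^2\|Q\nabla\varphi\|^2. \tag{4}$$

We first solve the Poisson equation for $L_A$ with low degree in $v$.

**Lemma 7.** Let $f$ have mean-zero coefficients in $L^2(\pi)$, and let $0<\iota<1/2$. Provided the degree of $\tilde{\mathbb E}$ permits, there is a test function $\varphi$ of degree at most $\deg_vf+Ck^4\beta^2\log(1/\iota)$ with $\|f-L_A\varphi\|\le\iota\|f\|$.

*Proof.* Assume $\|f\|>0$ and put $M=(k+1)\beta$. For a test function $\varphi$, let $N=\|H\|^2+\beta\|\nabla\varphi\|^2$. By (2) and (3),
$$\|L\varphi\|^2\le N,\qquad\|L_A\varphi\|^2\le k^2N.$$
Since $\operatorname{tr}(AH^2)=|H|_F^2+(k-1)|QH|_F^2$, (2) and Cauchy–Schwarz also give
$$\langle L_A\varphi,(L+M)\varphi\rangle\ge\|H\|^2-k\beta\|\nabla\varphi\|^2+M\|\nabla\varphi\|^2=N.$$
Expanding the square yields
$$\|(L+M)\varphi-k^{-2}L_A\varphi\|^2\le\|(L+M)\varphi\|^2-k^{-2}\|L\varphi\|^2.$$

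The operator $L$ does not involve $v$. It has spectral gap at least $1$, and $C_c^\infty$ is a core for it [BGL14]. Thus $\|L(L+M)^{-1}f\|\ge\|f\|/(1+M)$. Approximate the coefficients of $(L+M)^{-1}f$ in the graph norm of $L$. Since $1+M\le3k\beta$, this gives a test function of degree at most $\deg_vf$ with
$$\|f-k^{-2}L_A\varphi\|^2\le\left(1-\frac1{10k^4\beta^2}\right)\|f\|^2.$$
The residual has mean zero and degree at most $\deg_vf+2$. Iterate on the residual and add the resulting test functions. ∎

*Proof of Proposition 6.* Define
$$M_j(g)^2=\sum_{0\le i<j}\|\mathbb E_\pi[gY^i]\|^2.$$
For $P=\mathbb E_\pi[gY^i]$ we have $\|P\|^2=\langle g,PY^i\rangle\le\|g\|\,\|PY^i\|$. By Lemma 4, it follows that $M_j(g)\le\Gamma\|g\|$ for $j\le k$, where $\Gamma=(2k)^k$.

Put $K=20k\Gamma^2$ and $\iota=K^{-k}$. We prove by induction on $0\le j\le k$ that
$$j\|f\|^2\le\mathcal E(f)+K^j\left(M_j(f)^2+\iota\|f\|^2\right) \tag{5}$$
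for all $f$ with smooth coefficients in $H^1(\pi)$. The case $j=0$ is trivial.

Let $j\ge1$ and write $e=M_j(f)^2+\iota\|f\|^2$. Apply Lemma 7 to $f-\mathbb E_\pi f$, and set $g=L_A\varphi$ and $u=\partial_{\mathbf n}\varphi$. Using (4),
$$\|f-g\|\le M_j(f)+\iota\|f\|\le\sqrt{2e},\qquad\|u\|\le\|g\|\le2\|f\|.$$
Since $A\mathbf n=\mathbf n$, integration by parts gives $(i+1)\mathbb E_\pi[uY^i]=\mathbb E_\pi[gY^{i+1}]$. Hence
$$M_{j-1}(u)\le M_j(g)\le M_j(f)+\Gamma\|f-g\|\le2\Gamma\sqrt{2e}.$$
The induction hypothesis for $u$ now gives
$$(j-1)\|u\|^2\le\mathcal E(u)+12\Gamma^2K^{j-1}e.$$
Combining this with (4) and $j\le k$,
$$j\mathcal E(\varphi)=j\|u\|^2+jk\|Q\nabla\varphi\|^2\le\|g\|^2+12\Gamma^2K^{j-1}e.$$
Also $2\langle f,g\rangle=2\langle\nabla f,A\nabla\varphi\rangle\le\mathcal E(f)/j+j\mathcal E(\varphi)$. Therefore
$$\|f\|^2=\|f-g\|^2+2\langle f,g\rangle-\|g\|^2\le\frac{\mathcal E(f)}j+(2+12\Gamma^2K^{j-1})e,$$
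which proves (5).

Each of the $k$ levels raises the degree by $O(k^6\beta^2\log k)$, so all the norms used are defined. Finally take $j=k$, for which $M_k(f)=0$ and $K^k\iota=1$. ∎

## 4. A sum-of-squares Prékopa theorem

**Theorem 8.** Let $\tau\ge1$, $0<\varepsilon<1/2$ and $D=\lceil\tau/\varepsilon^2\rceil$. Let $S\in\mathrm{SLC}(\tau)$ have covariance $\Sigma$, and let $\tilde{\mathbb E}$ have degree at least $(\tau/\varepsilon)^C$. Let $\bar\nu$ be a probability measure with moments $\tilde{\mathbb E}\,\mathbb E\langle S,v\rangle^j$ for $j\le4D$.

Then $\tilde{\mathbb E}$ is, through degree $4$, a finite mixture $\mathbb E_\omega\tilde{\mathbb E}_\omega$ of pseudo-expectations, and there are centered log-concave laws $\lambda_\omega$ on $\mathbb R$ with
$$\operatorname{Var}\lambda_\omega=\tilde{\mathbb E}_\omega[v^T\Sigma v],\qquad W_1(\bar\nu,\mathbb E_\omega\lambda_\omega)\le C\varepsilon.$$

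*Proof.* Put $X=S/\varepsilon+G$, with $G$ an independent standard Gaussian, and $\Lambda=\tau/\varepsilon^2+1$. The potential of $X$ is smooth and has Hessian between $I/\Lambda$ and $I$. Set
$$\ell=\langle X,v\rangle,\qquad\eta=c/\Lambda^2,\qquad k=\lceil(C\Lambda/\eta)^{50}\rceil,$$
with $c$ small and $C$ large. In this proof, "regular" means $(\Lambda,k^6)$-regular. By Lemma 4 and quadrature, every pseudo-expectation $\tilde{\mathbb E}'$ of degree at least $2k^6$ has a regular *marginal*: a measure with moments $\tilde{\mathbb E}'\mathbb E\ell^j$ for $j\le k^6$.

### Step 1: a polynomial Gaussian kernel

Let $\kappa$ and $\Phi$ be the standard Gaussian density and distribution function. Put $N=k^5$, let $T$ be the Taylor polynomial of cosine of degree $2N-2$, and define
$$q(u)=\frac1{2\pi}\int_{-k}^ke^{-t^2/2}T(tu)\,dt.$$
The polynomials $g_0=q$, $g_1=uq$ and $g_2=\frac12+\int_0^uq$ approximate $\kappa$, $u\kappa$ and $\Phi$. Let $E$ be any of the three errors or their first derivatives. Fourier inversion and Taylor's theorem give
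$$|E(u)|\le C(1+|u|)\left(e^{-k^2/2}+\sum_{j=2N-1}^{2N}\frac{(k|u|)^j}{j!}\right).$$
Let $\nu$ be regular, $|y|\le2k$ and $u=y-s$. Then $\|k+|u|\|_{L^p(\nu)}\le4k\sqrt p$ for even $p\le k^6$. By Cauchy–Schwarz,
$$\|(k+|u|)^{2k}E(u)\|_{L^2(\nu)}\le k^{O(k)}\left(e^{-k^2/2}+(Ck^2/\sqrt N)^{2N-1}\right)\le k^{-10}. \tag{6}$$

Define polynomials in $v$ by $\xi_e(y)=\mathbb Eg_e(y-\ell)$, for $e=0,1,2$. For every pseudo-expectation of degree at least $2k^6$, (6) and Jensen's inequality give
$$|\tilde{\mathbb E}'\xi_e(y)|\le3/2,\qquad\|\partial_y\xi_e(y)\|\le2\qquad(|y|\le2k). \tag{7}$$

### Step 2: making the marginal nearly independent of $v$

We use reweighting, as in [BRS11, BKS17]. Consider the $O(k^3)$ statistics $\xi=\xi_e(y)$ with $y$ on a grid of spacing $k^{-2}$ in $[-2k,2k]$. Applying (7) to reweightings by squares shows that the functionals
$$\tilde{\mathbb E}^\pm[\,\cdot\,]=\frac{\tilde{\mathbb E}[(2\pm\xi)\,\cdot\,]}{2\pm\tilde{\mathbb E}\xi}$$
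are pseudo-expectations, of degree smaller by $O(k^6)$. With probabilities $(2\pm\tilde{\mathbb E}\xi)/4$, they average to $\tilde{\mathbb E}$.

While some statistic has pseudo-variance above $k^{-4}$, make this random update with that statistic. Its pseudo-mean moves by at least $k^{-4}/4$. All the pseudo-means are martingales, so $\sum_\xi(\tilde{\mathbb E}\xi)^2$ increases in expectation by at least $k^{-8}/16$ per update. This sum is $O(k^3)$. Thus the process terminates within $Ck^{12}$ updates with probability at least $1-1/k$. Stop it at that time in any case.

This defines the $\tilde{\mathbb E}_\omega$, at a total cost of $O(k^{18})$ in degree. Let $\nu_\omega$ be their marginals.

Until Step 5, fix an outcome in which the process terminated. Take all pseudo-norms with respect to $\tilde{\mathbb E}_\omega$, and write $\nu=\nu_\omega$. Let $\rho=\nu*\kappa$, with distribution function $F$. By (6), (7) and the variance bound on the grid, for all $|y|\le2k$,
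$$\|\xi_0(y)-\rho(y)\|+\|\xi_1(y)+\rho'(y)\|+\|\xi_2(y)-F(y)\|\le Ck^{-2}. \tag{8}$$
Note that $\rho$ and its first three derivatives are bounded by universal constants.

### Step 3: local log-concavity

We claim that
$$\rho^3(\log\rho)''\le Ck^{-1/10}\quad\text{on }[-k,k]. \tag{9}$$

Let $z\sim N(0,1)$ be independent of $X$. For a polynomial $f(\ell,z,v)$, define
$$\|f\|_*^2=\|f\|^2+\|\partial_\ell f\|^2+\|\partial_zf\|^2,\qquad\mathcal Q(f)=\|f\|^2-\|(\partial_z-\partial_\ell)f\|^2.$$
Apply Proposition 6 to the law of $(X/\sqrt\Lambda,z)$, with $\beta=\Lambda$ and $\mathbf n=(\sqrt\Lambda v,1)/\sqrt{\Lambda+1}$. In these coordinates,
$$\nabla f=(\sqrt\Lambda v\,\partial_\ell f,\ \partial_zf)=\sqrt{\Lambda+1}\,(\partial_\ell f)\,\mathbf n+(0,\ \partial_zf-\partial_\ell f).$$
So $\|Q\nabla f\|\le\|(\partial_z-\partial_\ell)f\|$, and we obtain
$$\mathcal Q(f)\le\frac\Lambda k\|f\|_*^2\qquad\text{if }\ \mathbb E[f(\ell+z)^i]=0\text{ for all }i<k. \tag{10}$$

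Fix $|y_0|\le k$ and put $\delta=k^{-1/10}$. Let $\psi(y)=\chi((y-y_0)/\delta)$, where $\chi$ is a fixed nonzero smooth function supported in $[-1,1]$. Let $H_j$ be the orthonormal Hermite polynomials, and set
$$K_y(\ell,z)=q(y-\ell)\sum_{j<k}H_j(y-\ell)H_j(z),$$
$$f=\int\psi(y)\left[(y-\ell)\xi_0(y)-\xi_1(y)\right]K_y(\ell,z)\,dy.$$
The reproducing property gives $\mathbb E_z[K_y(\ell+z)^i]=q(y-\ell)y^i$ for $i<k$. Hence
$$\mathbb E[f(\ell+z)^i]=\int\psi(y)y^i\left[\xi_1(y)\xi_0(y)-\xi_0(y)\xi_1(y)\right]dy=0.$$
The orthogonality is exact, so (10) applies.

We compare $f$ with the ordinary function
$$f^\circ(s,z)=\psi(s+z)\left[z\rho(s+z)+\rho'(s+z)\right].$$
For functions of $(s,z)$, define $\|\cdot\|_*$ and $\mathcal Q$ using $\nu\otimes N(0,1)$. This agrees with the earlier definitions for polynomials with numerical coefficients and degree at most $k^6/2$.

Let $K_y^\circ$ be $K_y$ with $\kappa$ in place of $q$. Cramér's bound $|H_j(u)|\le2e^{u^2/4}$ and the identity $H_j'=\sqrt jH_{j-1}$ give the first inequality below. The second follows from (6) and $|H_j|,|H_j'|\le(k+|u|)^k$. For $e\in\{0,1\}$, $|y|\le2k$ and *every* regular measure,
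$$\|(y-s)^eK_y^\circ\|_*\le Ck,\qquad\|(y-s)^e(K_y-K_y^\circ)\|_*\le Ck^{-9}. \tag{11}$$

We pass from $f$ to $f^\circ$ in three moves.

1. Replace $\xi_0,\xi_1$ by $\rho,-\rho'$. Applying (11) to the marginal of the reweighting by $P^2$ gives $\|P(y-\ell)^eK_y\|_*\le Ck\|P\|$. Taking for $P$ the differences in (8), this move costs $O(1/k)$ in $\|\cdot\|_*$. The coefficients are now numerical.
2. Replace $K_y$ by $K_y^\circ$, at cost $O(k^{-9})$. The result is exactly the projection of $f^\circ$ onto Hermite degrees below $k$ in $z$.
3. Remove the projection. For $j\le2$, the derivatives of $f^\circ$ of order $j$ are at most $C\delta^{-j}(1+|z|)$. The part of a function $g$ in Hermite degrees at least $k-1$ has norm at most $\|\partial_zg\|/\sqrt{k-1}$. Applied to $f^\circ$ and its first derivatives, this bounds the cost by $O(\delta^{-2}k^{-1/2})=O(\delta^3)$.

Since $\|f^\circ\|_*=O(1/\delta)$, we get $\|f\|_*=O(1/\delta)$ and $|\mathcal Q(f)-\mathcal Q(f^\circ)|=O(\delta^2)$. As $\Lambda\le\sqrt k$, (10) gives $\mathcal Q(f^\circ)\le C\delta^2$.

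Now put $y=s+z$. We have $(\partial_z-\partial_s)f^\circ=\psi(y)\rho(y)$. The integrals $\int(y-s)^j\kappa(y-s)\,d\nu(s)$ for $j=0,1,2$ equal $\rho$, $-\rho'$ and $\rho+\rho''$. Consequently
$$\mathcal Q(f^\circ)=\int\psi^2\,\rho\,(\rho\rho''-\rho'^2)\,dy.$$
The function $\rho(\rho\rho''-\rho'^2)=\rho^3(\log\rho)''$ is $C$-Lipschitz, and $\int\psi^2=\delta\int\chi^2$. Its value at $y_0$ is therefore at most $C\delta$. This proves (9).

### Step 4: from local to global

Inequality (9) says little where $\rho$ is small, so we need a lower bound on $\rho$. The Poincaré inequality for $X$ gives
$$\|g_2(y-\ell)\|^2-\|\xi_2(y)\|^2\le\Lambda\|q(y-\ell)\|^2.$$
Use (6), (8), $\kappa^2\le\kappa$ and $\Phi(1-\Phi)\le2\kappa$. For $|y|\le k$ we obtain
$$F(y)(1-F(y))\le3\Lambda\rho(y)+Ck^{-2}. \tag{12}$$

The density $\rho$ is centered. Its second moment is at most $3\Lambda$, and its fourth is $O(\Lambda^2)$. On the interval $J=\{\eta\le F\le1-\eta\}$, Chebyshev's inequality gives $y^2\le3\Lambda/\eta$, and (12) gives $\rho\ge\eta/(12\Lambda)$. By (9),
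$$(\log\rho)''\le a:=C(\Lambda/\eta)^3k^{-1/10}\quad\text{on }J.$$
Thus the probability density $\rho^\flat\propto\mathbf 1_J\,\rho\,e^{-ay^2/2}$ is log-concave. Our choice of $k$ ensures $ay^2\le\eta$ on $J$, so $\rho^\flat=(1+O(\eta))\rho$ there. Cauchy–Schwarz outside $J$ gives
$$\int(1+y^2)|\rho-\rho^\flat|\,dy\le C\Lambda\sqrt\eta\le1.$$

### Step 5: conclusion

It follows that $W_1(\nu_\omega,\rho^\flat)=O(1)$. Also, $\rho^\flat$ has mean $O(1)$ and variance $\varepsilon^{-2}\tilde{\mathbb E}_\omega[v^T\Sigma v]+O(1)$. Recentering and rescaling remove these two errors at cost $O(1)$ in $W_1$, since $|\sqrt s-\sqrt t|\le\sqrt{|s-t|}$.

Dilate the result by $\varepsilon$ to obtain $\lambda_\omega$. It is within $O(\varepsilon)$ of the dilate $\nu_\omega^\varepsilon$ of $\nu_\omega$. For outcomes in which Step 2 did not terminate, let $\lambda_\omega$ be Gaussian with the required variance. These outcomes contribute $O(\varepsilon\sqrt\Lambda/k)$ in total.

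Finally, $\mathbb E_\omega\nu_\omega^\varepsilon$ and $\bar\nu*N(0,\varepsilon^2)$ both have moments $\tilde{\mathbb E}\,\mathbb E\langle S+\varepsilon G,v\rangle^j$ for $j\le4D$. By Lemmas 4 and 5, they are within $O(\varepsilon)$ in $W_1$. The latter is within $\varepsilon$ of $\bar\nu$. ∎

## 5. General log-concave laws

Let $X$ be isotropic and log-concave, with Poincaré constant $C_P\ge1$. Fix $0<\gamma<1/2$ and set
$$\varepsilon_0=\gamma^5,\qquad\tau=C_P^2/\varepsilon_0^2,\qquad D=\lceil\tau/\varepsilon_0^2\rceil.$$
From now on, $\hat h$ is the polynomial of Lemma 5 with parameters $(2\tau,D)$.

We condition on a very noisy observation. This is stochastic localization [Eld13] at a single time; localization was used for moment certificates in [Sto26]. Put
$$Z=X+\sqrt\tau G,\qquad R=\mathbb E[X\mid Z],\qquad S=X-R.$$
Given $Z$, we have $S\in\mathrm{SLC}(\tau)$. Let $\Sigma_Z$ be its conditional covariance. High-degree polynomials will be applied only to $S$, and $R$ will enter only quadratically. This keeps the degree polynomial even when $X$ has exponential tails.

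For every square-integrable $f$,
$$\operatorname{Var}\big(\mathbb E[f(X)\mid Z]\big)\le\frac{C_P}\tau\operatorname{Var}f(X). \tag{13}$$
Indeed, the adjoint of $f\mapsto\mathbb E[f(X)\mid Z]$ is $Tg(x)=\mathbb Eg(x+\sqrt\tau G)$. We have $\nabla Tg=\tau^{-1/2}\mathbb E[g(x+\sqrt\tau G)G]$, so Bessel's inequality gives $|\nabla Tg|^2\le T(g^2)/\tau$. By the Poincaré inequality, $T$ has squared norm at most $C_P/\tau$ on mean-zero functions.

Write $\ell=\langle X,v\rangle$. The Poincaré inequality gives $\|\ell^2-1\|^2\le4C_P$. Applying (13) to $\ell$ and $\ell^2$,
$$\|\langle R,v\rangle\|\le\varepsilon_0,\qquad\|\mathbb E[\ell^2\mid Z]-1\|\le2\varepsilon_0. \tag{14}$$

Let $\mathrm{LC}(h)$ be the supremum of $\int h\,d\lambda$ over isotropic log-concave laws $\lambda$ on $\mathbb R$. We claim that for every $1$-Lipschitz $h$ and every pseudo-expectation of sufficiently large degree $\mathrm{poly}(1/\gamma)$,
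$$\tilde{\mathbb E}\,\mathbb E\,\hat h(\langle S,v\rangle)\le\mathrm{LC}(h)+O(\varepsilon_0). \tag{15}$$

To see this, fix $Z$ and apply Theorem 8 with accuracy $\varepsilon_0$. Note that $v^T\Sigma_Zv=\mathbb E[\ell^2\mid Z]-\langle R,v\rangle^2$. Rescaling each $\lambda_\omega$ to variance one therefore has average $W_1$ cost at most
$$\mathbb E_\omega\big|\tilde{\mathbb E}_\omega[v^T\Sigma_Zv]-1\big|\le\Delta(Z):=\left(\tilde{\mathbb E}(\mathbb E[\ell^2\mid Z]-1)^2\right)^{1/2}+\tilde{\mathbb E}\langle R,v\rangle^2.$$
By Lemma 5, $\tilde{\mathbb E}\,\mathbb E[\hat h(\langle S,v\rangle)\mid Z]\le\mathrm{LC}(h)+O(\varepsilon_0)+\Delta(Z)$. Averaging over $Z$ and using (14) proves (15).

Now write the sample as $x_i=S_i+R_i$, using independent copies of $(S,R)$. This decomposition is used only in the analysis. Put $s_i=\langle S_i,v\rangle$ and $r_i=\langle R_i,v\rangle$, and write $\operatorname{avg}$ for the average over $i$.

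For a pseudo-expectation with $w_i^2=w_i$, quadrature gives positive measures $\nu_1,\nu_0$ such that, for $\deg P\le4D$,
$$\int P\,d\nu_1=\tilde{\mathbb E}\operatorname{avg}w_iP(s_i),\qquad\int P\,d\nu_0=\tilde{\mathbb E}\operatorname{avg}(1-w_i)P(s_i).$$
Let $\nu=\nu_0+\nu_1$.

**Proposition 9.** There is $m=\mathrm{poly}(1/\gamma)$ such that, for $n\ge d^m$, with probability at least $1-\gamma$ the following hold for all such degree-$m$ pseudo-expectations.

**(a)** $\tilde{\mathbb E}\operatorname{avg}r_i^2=O(\varepsilon_0^2)$ and $\int s^2d\nu\le2$. Also, $\|h-\hat h\|_{L^4(\nu)}=O(\varepsilon_0)$ for every $1$-Lipschitz $h$.

**(b)** $\nu[a,b]\le p[a,b]+O(\gamma)$ for all $a\le b$.

**(c)** If $\tilde{\mathbb E}$ satisfies $w_i(\langle x_i,v\rangle-a)\ge0$ for all $i$, then $\nu_1(-\infty,a-\gamma)=O(\gamma)$. The analogous statements hold for upper bounds on $\langle x_i,v\rangle$, and for $1-w_i$ and $\nu_0$.

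*Proof.* By log-concavity and Jensen's inequality, the coordinates of $S$ and $R$ have $L^p$ norms $O(p)$. By Chebyshev's inequality and a union bound, with probability at least $1-\gamma$ all their empirical moments of order at most $4D$ are within $\tau^{-1}(Cd)^{-4D}$ of their means. Assume this event.

Every monomial in $v$ has pseudo-expectation of absolute value at most $1$. So Lemma 4, applied given $Z$, shows that $\nu$ is $(2\tau,4D)$-regular. Now (14), $\operatorname{Cov}S\preceq I$ and Lemma 5 give (a).

By (15) and the coefficient bound in Lemma 5, $\int h\,d\nu\le\mathrm{LC}(h)+O(\varepsilon_0)$ for every $1$-Lipschitz $h$. Take $h=(\gamma-\operatorname{dist}(\cdot,[a,b]))_+$ and divide by $\gamma$. The density bound $1$ gives (b).

For (c), first suppose $|a|\le1/\gamma$, and take $h(s)=\min\{(a-s)_+,1\}$. Multiply the $i$th constraint by $\hat h(s_i)^2$ and average. By Cauchy–Schwarz and (a),
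$$\int(a-s)\hat h^2d\nu_1\le\tilde{\mathbb E}\operatorname{avg}w_i\hat h(s_i)^2r_i\le\left(\int\hat h^4d\nu_1\right)^{1/2}O(\varepsilon_0)=O(\varepsilon_0).$$
Replacing $\hat h$ by $h$ on the left costs at most
$$\|a-s\|_{L^2(\nu)}\|h-\hat h\|_{L^4(\nu)}\|h+\hat h\|_{L^4(\nu)}=O(\varepsilon_0/\gamma).$$
The function $(a-s)h^2$ is nonnegative, and is at least $\gamma^3$ for $s\le a-\gamma$. So that half-line has $\nu_1$-mass $O(\varepsilon_0/\gamma^4)=O(\gamma)$.

If $a<-1/\gamma$, use Chebyshev's inequality for $\nu$. If $a>1/\gamma$, the constraints also hold with $1/\gamma$ in place of $a$. That case and Chebyshev's inequality give $\nu_1(\mathbb R)=O(\gamma)$. The remaining statements are symmetric. ∎

*Proof of Theorem 1.* Under (1), parts (b) and (c) give
$$\tilde{\mathbb E}\operatorname{avg}w_i=\nu_1(\mathbb R)\le\nu[a-\gamma,b+\gamma]+O(\gamma)\le p[a,b]+O(\gamma).$$
Take $\gamma=c\varepsilon$. ∎

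## 6. Algorithms

As is customary, we treat explicitly bounded semidefinite programs as solvable in polynomial time and ignore numerical precision.

### 6.1 List-decodable regression

We first pass from the sphere to the ball. Put $W=\operatorname{avg}w_i$ and $U=\operatorname{avg}w_i\langle x_i,v\rangle^2$.

**Lemma 10.** On the event of Proposition 9, every pseudo-expectation of sufficiently large degree $\mathrm{poly}(1/\gamma)$ with $w_i^2=w_i$ and $|v|^2\le1$ satisfies
$$\tilde{\mathbb E}[W|v|^2]\le C\gamma+2\gamma^{-2}\tilde{\mathbb E}U.$$

*Proof.* On the sphere, parts (a) and (b) give
$$\tilde{\mathbb E}W\le\nu[-\gamma,\gamma]+\gamma^{-2}\int s^2d\nu_1\le C\gamma+2\gamma^{-2}\tilde{\mathbb E}U.$$
Set $t=|v|^2$ and $P=(C\gamma-W)t+2\gamma^{-2}U$, and take $m$ even.

Let $\mathcal L$ be any functional of large enough degree that is nonnegative on squares and satisfies $w_i^2=w_i$. For $g$ homogeneous of degree $j$ in $v$, define $\mathcal L'g=\mathcal L[t^{m-j/2}g]$ if $j$ is even, and $\mathcal L'g=0$ otherwise. This functional satisfies $|v|^2=1$ and $w_i^2=w_i$. It is nonnegative on squares of degree at most $m$, because for homogeneous parts $g_j$,
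$$\mathcal L'\Big(\sum_jg_j\Big)^2=\mathcal L\Big[\Big(\sum_{j\text{ even}}t^{(m-j)/2}g_j\Big)^2+t\Big(\sum_{j\text{ odd}}t^{(m-j-1)/2}g_j\Big)^2\Big].$$
The sphere inequality therefore gives $\mathcal L[t^{m-1}P]\ge0$.

Let $b_j^N=\binom Njt^j(1-t)^{N-j}$. These polynomials sum to $1$, and each functional $\tilde{\mathbb E}[t^i(1-t)^{i'}\,\cdot\,]$ is nonnegative on squares. For $j\ge m$, it follows that $\tilde{\mathbb E}[b_j^NP]\ge0$. For $j<m$, use that $P+t$ is a sum of squares modulo $w_i^2=w_i$, and that $tb_j^N=\frac{j+1}{N+1}b_{j+1}^{N+1}$. Summing gives $\tilde{\mathbb E}P\ge-m/N$. Take $N=\lceil m/\gamma\rceil$. ∎

*Proof of Theorem 2.* We iterate the voting scheme of [KKK19]. Let $\mathcal I$ be the set of inliers, and assume Lemma 10 holds for them with $\gamma=c\alpha$.

Suppose a list $(\theta_j)$ contains a point within $B\ge C\zeta\alpha^{-3/2}$ of $\theta^*$. Consider families of unnormalized pseudo-expectations $\tilde{\mathbb E}_j$ of degree $\mathrm{poly}(1/\alpha)$ in $(\theta,w)$, with $\sum_j\tilde{\mathbb E}_j1=1$, where $\tilde{\mathbb E}_j$ satisfies
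$$w_i^2=w_i,\qquad\sum_iw_i=\alpha n,\qquad|\theta-\theta_j|^2\le B^2,\qquad\sum_iw_i(y_i-\langle x_i,\theta\rangle)^2\le\alpha n\zeta^2.$$
Minimize $|u|^2$, where $u_i=\sum_j\tilde{\mathbb E}_jw_i$. The true solution is feasible and has $u=\mathbf 1_{\mathcal I}$. First-order optimality therefore gives
$$\sum_{i\in\mathcal I}u_i\ge|u|^2\ge\alpha^2n.$$

Draw $(i,j)$ with probability $\tilde{\mathbb E}_jw_i/(\alpha n)$, and form the vote
$$\theta_{ij}=\tilde{\mathbb E}_j[w_i\theta]\big/\tilde{\mathbb E}_jw_i.$$
Then $i\in\mathcal I$ with probability at least $\alpha$. By Cauchy–Schwarz, $|\theta_{ij}-\theta_j|\le B$.

Let $B_j=B+|\theta_j-\theta^*|$. The vector $v=(\theta-\theta^*)/B_j$ satisfies $|v|^2\le1$ under $\tilde{\mathbb E}_j$. On the inliers, the two residual bounds give $\tilde{\mathbb E}_jU\le(4\zeta^2/B^2)\tilde{\mathbb E}_j1$. Cauchy–Schwarz and Lemma 10 yield
$$\sum_j\sum_{i\in\mathcal I}\frac{\tilde{\mathbb E}_jw_i}{\alpha n}\cdot\frac{|\theta_{ij}-\theta^*|^2}{B_j^2}\le C\gamma+\frac{8\zeta^2}{\gamma^2B^2}\le\frac\alpha{50}.$$
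By Markov's inequality, $|\theta_{ij}-\theta^*|\le B_j/5$ with probability at least $\alpha/2$. In that case $B_j\le2B+B_j/5$, so the vote is within $B/2$ of $\theta^*$.

Start with the list $\{0\}$ and $B=B_0$. Repeatedly replace the list by independent votes and halve $B$, until $B\le\eta+C\zeta\alpha^{-3/2}$. There are $T=O(\log(B_0/\eta))$ rounds. Draw $O(\alpha^{-1}\log(T+1))$ votes in each round, except for $O(1/\alpha)$ in the last. A union bound completes the proof. ∎

### 6.2 Universal testable learning

*Proof of Theorem 3.* Put $\gamma=c\varepsilon$ and $\mathcal T=\{j\gamma:|j|\le\lceil\gamma^{-2}\rceil\}$. This grid divides $\mathbb R$ into closed cells, two of them unbounded. Each cell $[a,b]$ has $p[a,b]\le\gamma$.

**One trial.** Draw $2n$ examples, where $n=d^{\mathrm{poly}(1/\varepsilon)}$, and ignore the labels of the second half. Minimize the linear objective $\operatorname{avg}_{i\le n}|\tilde{\mathbb E}w_i-y_i|$ over $t\in\mathcal T$ and pseudo-expectations of degree $\mathrm{poly}(1/\varepsilon)$ satisfying, for $i\le2n$,
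$$|v|^2=1,\qquad w_i^2=w_i,\qquad w_i(\langle x_i,v\rangle-t)\ge0,\qquad(1-w_i)(t-\langle x_i,v\rangle)\ge0.$$
Call the optimum $\mathrm{val}$. Let $\mathrm{slab}$ be the largest value, over all cells, of the relaxation (1) on the first half. Put $\mathrm{LB}=\mathrm{val}-\mathrm{slab}$. Moving a threshold to an endpoint of its cell affects only points projecting into that cell. Hence, for any data, $\mathrm{LB}$ is at most the empirical error of every halfspace on the first half.

The trial's classifier $h$ acts as follows. On input $x$, choose $J$ uniformly from $\{n+1,\dots,2n\}$ and replace $x_J$ by $x$. Solve the program with a fixed deterministic solver, and output $1$ with probability $\tilde{\mathbb E}w_J$.

**The algorithm.** Run $O(1/\gamma)$ independent trials. Use fresh examples to estimate each classifier's error within $\varepsilon/8$. Output a classifier whose estimate is at most its trial's $\mathrm{LB}+\varepsilon/2$, and reject if there is none.

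**Soundness.** Apply Hoeffding's inequality to one near-optimal halfspace. With high probability, $\mathrm{LB}\le\mathrm{opt}+\varepsilon/4$ in every trial. Any output then has error at most $\mathrm{opt}+\varepsilon$.

**Completeness.** Apply Proposition 9 to each half, with $\gamma^2$ in place of $\gamma$. Let $g_t$ increase linearly from $0$ to $1$ on $[t-\gamma^2,t+\gamma^2]$ and be constant on either side. By (a), there is a polynomial $P_t$, independent of the sample, with $\|P_t-g_t\|_{L^4(\nu)}=O(\gamma^8)$. By (b) and (c), every feasible solution satisfies, on each half,
$$\tilde{\mathbb E}\operatorname{avg}(w_i-P_t(s_i))^2=\int(1-P_t)^2d\nu_1+\int P_t^2d\nu_0=O(\gamma^2).$$
So $\operatorname{avg}|\tilde{\mathbb E}w_i-y_i|$ on each half is within $O(\gamma)$ of the pseudo-expectation of
$$\operatorname{avg}\left[y_i+(1-2y_i)P_t(\langle S_i,v\rangle)\right].$$
This is a polynomial in $v$. Its $d^{\mathrm{poly}(1/\varepsilon)}$ coefficients are averages of independent variables of variance at most $\exp(\mathrm{poly}(1/\varepsilon))$. By Chebyshev's inequality, with probability at least $1-\gamma$, the coefficient vectors of the two halves are within $\gamma$ in $\ell_1$ for every $t\in\mathcal T$.

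Replacing $x_J$ by a fresh point preserves the law of the sample. Therefore, in expectation over the trial,
$$\mathbb E\operatorname{err}(h)=\mathbb E\operatorname{avg}_{i>n}|\tilde{\mathbb E}w_i-y_i|\le\mathbb E\,\mathrm{val}+O(\gamma).$$
Theorem 1 gives $\mathbb E\,\mathrm{slab}=O(\gamma)$. Thus $\operatorname{err}(h)-\mathrm{LB}$ is at least $-1$ and has mean at most $C\gamma$. By Markov's inequality, it is at most $(C+1)\gamma\le\varepsilon/4$ with probability at least $\gamma/3$. With the constants chosen suitably, some trial is accepted with probability at least $0.99$. ∎
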